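\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mk}{\mathfrak}
\newcommand{\eps}{\epsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\title[Minimal surfaces of every large genus]{Existence of embedded minimal surfaces of every large genus in a three-manifold with an arbitrary metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

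\begin{abstract}
Every closed orientable Riemannian three-manifold contains a closed connected orientable embedded minimal surface of each sufficiently large genus. We also show that every neighborhood of a degenerate stable minimal sphere with an expanding neighborhood contains infinitely many embedded minimal surfaces of each genus, spheres included. The proofs combine gluing with min-max in finite dimensions.
\end{abstract}

\maketitle

\section{Introduction}

By the solution of Yau's Problem 88 \cite{Yau} due to Marques--Neves \cite{MN} and Song \cite{Song}, every closed Riemannian three-manifold contains infinitely many closed embedded minimal surfaces. That theorem does not say which surfaces occur. Chu--Li--Wang have singled out the following question.

\begin{problem}[\cite{CLW}]
In a given Riemannian three-manifold, construct embedded minimal surfaces of prescribed genus.
\end{problem}

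Some genera may be missing: a hyperbolic manifold has no minimal spheres or tori. We show that only finitely many can be missing, whatever the metric (the result is restated and proved as Theorem \ref{thm:main}).

\begin{theoremA}
Let $(M,g)$ be a closed orientable three-manifold with a smooth Riemannian metric. For every sufficiently large integer $\mk g$, there is a closed connected orientable embedded minimal surface of genus $\mk g$ in $(M,g)$.
\end{theoremA}

Results of this kind go back to Lawson \cite{Law} for the round sphere and Traizet \cite{Tra} for flat tori. The Simon--Smith min-max theory \cite{Smi} applies to all metrics, but bounds the genus only from above. Using the multiplicity one theorem of Wang--Zhou \cite{WZ1}, Chu--Li \cite{CL} found five minimal tori, and Chu \cite{Chu} minimal surfaces of every genus, in three-spheres of positive Ricci curvature. For a general manifold, the closest result that we know is that of Chu--Stern \cite{CSt}. They showed that a generic metric admits embedded minimal surfaces with bounded area and arbitrarily large genus, by doubling a nondegenerate surface of index one.

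For an arbitrary metric, the main obstacle is a degenerate stable surface, onto which min-max sequences can collapse with multiplicity. Wang--Zhou \cite{WZ2} recently proved that every Riemannian $S^3$ contains two embedded minimal spheres. They reduce to the case of a degenerate stable sphere with an expanding neighborhood, and show that such a sphere cannot be the only one. Our second theorem replaces this one additional sphere by infinitely many, locates them, and allows any genus.

We call a compact connected set $P\subset M$ a \emph{crest} if a neighborhood of $P$ is foliated by closed surfaces of constant mean curvature, $P$ is a component of the set where the leaf area $A$ takes its maximum $A_0$, and $A''=0$ on $P$. One-sided leaves are counted twice, and $P=M$ is allowed. The sphere considered in \cite{WZ2} is a crest. Let $\mk h$ be the genus of the two-sided leaves. Let $\mk e\in\{0,1,2\}$ be the number of one-sided leaves in $P$, except that $\mk e=1$ if the leaves of $P$ fiber $M$ over a circle.

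\begin{theoremB}
Let $P$ be a crest, $O$ a neighborhood of $P$, and $n\geq0$ an integer. For every large even $k$, the set $O$ contains a closed connected orientable embedded minimal surface of genus $k\mk h+n+\mk e$ and area $kA_0+o(1)$.
\end{theoremB}

For example, the convex hypersurface $\{x_1^2+x_2^2+x_3^2+x_4^4=1\}$ contains embedded minimal surfaces of each genus with arbitrarily large area. This should be compared with the compactness theorem of Choi--Schoen \cite{CS} for positive Ricci curvature. If $M$ has no crest, the surfaces in Theorem A can be chosen with uniformly bounded area. We do not prove such a bound when there is a crest.

\subsection{Difficulties and ideas of the proof}

Following Song \cite{Song}, we cut $M$ along stable surfaces. We cannot assume that there are finitely many of them, but the outcome is still simple: $M$ has either a crest or a \emph{core}, that is, a piece with contracting boundary and no stable surface inside. We treat the two cases by two constructions.

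\begin{itemize}
\item \emph{Stacks.} Near a crest we join $k$ leaves by catenoids, and use one Costa--Hoffman--Meeks surface to adjust the genus. The area is approximately
\[
\sum_i A(t_i)+c\sum_i\frac{(t_{i+1}-t_i)^2}{|\log(t_{i+1}-t_i)|},
\]
where $t_i$ are the heights of the leaves. Since $A''=0$, this exceeds $kA_0$ for a very short stack. For large $k$ it is less than $kA_0$ if the stack is spread out. Hence there is a min-max value above $kA_0$.

\item \emph{Doubles.} In a core we join two copies of a two-sided minimal surface of least area by $N$ catenoids. The surfaces of least area may be degenerate and need not be isolated, so the base surface must be one of the unknowns.
\end{itemize}

One gluing statement reduces both constructions to finite dimensions, with no nondegeneracy assumption on the configuration of necks. The main difficulty is to keep the min-max point inside the range where gluing is valid. First order balancing does not prevent the necks from crowding along a curve. We exclude this by a bound on the Morse index that is independent of the number of necks.

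Several ideas come from earlier work. The use of many leaves joined by necks, and the loss of area for large $k$, come from \cite{WZ2}. Rotationally symmetric minimal spheres with many sheets appear in \cite{HNR,BP}, and other stacks in \cite{Tra,Wiy}. Theorem B is an analogue of Hingston's theorem on degenerate closed geodesics \cite{Hin}, and the truncation in Section \ref{ss:minmax} is modeled on the one used for periodic orbits in \cite{HZ}. Describing the sheets by Green functions is the linearized doubling method of Kapouleas and Kapouleas--McGrath \cite{Kap,KM}. Locating the necks of a double by a Coulomb-type energy is due to Chu--Stern \cite{CSt}. Section \ref{sec:core} follows the arguments of \cite{MR,KMN} on surfaces of least area.

\subsection{Organization}
Section \ref{sec:pre} fixes notation, proves the alternative between crests and cores, and recalls the model surfaces. Section \ref{sec:glue} contains the gluing statement. We construct stacks and prove Theorem B in Section \ref{sec:stack}, and construct doubles in Section \ref{sec:double}. Section \ref{sec:core} treats cores and completes the proof of Theorem A.

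\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
Surfaces in $M$ are closed, connected and embedded unless stated otherwise, and $|\Sigma|$ denotes area. We may assume that $M$ is connected.
\begin{itemize}
\item A minimal surface is called \emph{stable} if its two-sided cover is stable.
\item A region foliated by two-sided surfaces has coordinates $(x,t)\in\Sigma\times I$ in which $g=\phi^2dt^2+g_t$. The leaf at height $t$ has area density $\mu_t$, area $A(t)$ and mean curvature $H$. We write
\[
\partial_t\mu_t=H\phi\,\mu_t,\qquad \partial_t^2\mu_t=q_t\,\mu_t,\qquad L_t=-\operatorname{div}(\phi^2\nabla\,\cdot\,)+q_t .
\]
We identify functions and densities on a leaf by means of $\mu_t$.
\item The area density of the graph of $t+v$ is
\begin{equation}\label{eq:graph}
\sqrt{1+\phi^2|\nabla v|^2}\,\mu_{t+v}=\mu_t+v\,\partial_t\mu_t+\tfrac12\big(\phi^2|\nabla v|^2+q_tv^2\big)\mu_t+O\big(|v|^3+|v||\nabla v|^2+|\nabla v|^4\big).
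\end{equation}
\item We use the Hadamard parametrix in the following form. Near the diagonal, a Green function of $L_t$ equals $G'\log(1/\dist)+G''$. Here $G'$ and $G''$ are as regular as we wish in both points and in all parameters, and $G'=(2\pi\phi^2)^{-1}$ on the diagonal.
\end{itemize}

\subsection{Crests and cores}
Let $\Sigma$ be stable. On graphs over its two-sided cover, the map $(u,c)\mapsto(H(u)-c,\int u)$ has invertible linearization, and the resulting curve of constant mean curvature graphs has positive velocity. Thus a neighborhood of $\Sigma$ is foliated by constant mean curvature surfaces, and every such surface that is a small graph is a leaf. A minimal leaf has $q_t=H'\phi$, so it is stable exactly when $A''\geq0$.

Suppose that stable leaves do not accumulate at $\Sigma$ on the side $t>0$. Then all small positive critical points of $A$ are nondegenerate maxima, so $A'(t)\neq0$ for small $t>0$. We call this side \emph{contracting} if $A'>0$, and \emph{expanding} if $A'<0$.

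\begin{definition}
A \emph{core} is a compact manifold $U$ that is the metric completion of a connected open subset of $M$, has no stable surface in its interior, and has (possibly empty) boundary consisting of stable surfaces that are contracting on the side of $U$.
\end{definition}

\begin{proposition}\label{prop:alternative}
The manifold $(M,g)$ contains a crest or a core.
\end{proposition}

\begin{proof}
Let $\mathscr S$ be a maximal family of pairwise disjoint stable surfaces. If it is empty, then $M$ is a core. The members of $\mathscr S$ have uniformly bounded curvature \cite{Sch}.

We claim that they have bounded area. If not, choose $\Sigma_j\in\mathscr S$ with $|\Sigma_{j+1}|\geq10|\Sigma_j|$, and cut $M$ along the first $m$ of them. The dimension of $H_2(M;\mb Z_2)$ bounds both the first Betti number of the dual graph and the number of disjoint one-sided surfaces in $M$. So at least $m/2-C$ pieces have at most two boundary components and contain no one-sided surface. One of these pieces has volume $O(1/m)$. Disjoint sheets of bounded curvature are almost parallel where they are close. Hence each inward normal geodesic of this piece returns to the boundary, almost orthogonally, after length $o(1)$; otherwise the piece would contain a ball of definite size. The piece is therefore a product whose two boundary components have area ratio $1+o(1)$. This is a contradiction.

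It follows that every sequence in $\mathscr S$ subconverges smoothly to a stable surface, or to the double cover of one. The limit crosses no member of $\mathscr S$, so it lies in $\mathscr S$ by the maximum principle and maximality. Hence $\mathscr S$ consists of leaves of finitely many of the above foliations. Each component of $M\setminus\bigcup\mathscr S$ then has compact completion, and each of its finitely many boundary components is contracting or expanding. Suppose that none of these regions is a core.

Let $A_0$ be the largest area in $\mathscr S$, with one-sided surfaces counted twice. Let $P$ be a component of $\bigcup\mathscr S$ on which it is attained. We show that $A\leq A_0$ near $P$. On a region bounded by two consecutive stable leaves near $P$, the function $A$ is monotone, since otherwise that region is a core. It remains to exclude a region $U$ with a contracting boundary component $\Gamma$ of area $A_0$. Push the expanding boundary components of $U$ slightly inward. This gives a mean convex region, with a new boundary component $\Gamma'$ of area less than $A_0$. An area minimizer in the integral homology class of $\Gamma'$ is a union of stable surfaces, hence of contracting boundary components. It must meet an interior arc from $\Gamma$ to $\Gamma'$, so it contains $\Gamma$. This contradicts $|\Gamma'|<A_0$.

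Thus $A\leq A_0$ near $P$, and stability gives $A''=0$ on $P$. Any interval of leaves of area $A_0$ that meets $P$ consists of stable leaves and lies in $P$. So $P$ is a crest.
\end{proof}

\subsection{Model surfaces}\label{ss:models}
We use two families of complete embedded minimal surfaces $\mc M(a)\subset\mb R^2_y\times\mb R_z$ with $\mc M(\lambda a)=\lambda\mc M(a)$. Their ends, listed from bottom to top, are graphs
\begin{equation}\label{eq:ends}
z=a_e\log|y|+\beta_e(a)+O(|a|^2/|y|),\qquad \textstyle\sum_e a_e=0 .
\end{equation}
The first family consists of the catenoids, with $a=(-\rho,\rho)$ and $\beta=a\log(2/\rho)$.

For the second, fix $n\geq1$. The Costa--Hoffman--Meeks surface of genus $n$ has $a=(-1,0,1)$ after scaling \cite{HM}. Its bounded Jacobi fields all come from translations and the rotation about the vertical axis \cite{Nay,Mor}. Near such a surface, the embedded minimal surfaces with three horizontal ends form a six-dimensional manifold, whose tangent space consists of the Jacobi fields of at most logarithmic growth \cite{PR}. A slice for the rigid motions gives the family $\mc M(a)$, for $a$ in a narrow cone about $(-1,0,1)$.

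Green's formula for two Jacobi fields $\partial_a\mc M$ shows that $d\beta$ is symmetric, and scaling gives $d\beta(a)=\beta-a$. Hence, on $\{\sum a_e=0\}$,
\begin{equation}\label{eq:B}
dB=\beta\cdot da,\qquad\text{where } B(a)=\tfrac12a\cdot\beta+\tfrac14|a|^2 .
\end{equation}
The first variation formula for the position vector gives
\begin{equation}\label{eq:modelarea}
|\mc M(a)\cap\{|y|\leq r\}|=\sum_e\Big(\pi r^2+\pi a_e(a_e\log r+\beta_e)-\frac\pi2a_e^2\Big)+O(|a|^3/r).
\end{equation}

The decaying Jacobi fields are spanned by fields $J_\alpha$, which come from horizontal translations and, in the second family, from the rotation. Fix compactly supported densities $Z_\alpha$ that are dual to the $J_\alpha$ and orthogonal to the vertical translation and to $\partial_a\mc M$. We choose them compatibly with scaling, and with rotation for the catenoid. The ends are conformally cylindrical. So for $0<\delta<1$ the Jacobi operator is Fredholm on H\"older spaces with weight $|y|^\delta$, and its cokernel is dual to the span of the $J_\alpha$. Therefore, for a density $f$ that is bounded in the cylindrical H\"older norm, the Jacobi equation with right side $f$ can be solved modulo the $Z_\alpha$, with
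\begin{equation}\label{eq:modellinear}
w\perp Z_\alpha,\qquad |w|\leq C(1+|y|/|a|)^\delta\,\|f\| .
\end{equation}

\subsection{Min-max in finite dimensions}
\begin{lemma}\label{lem:mm}
Let $\Phi$ be a $C^2$ function on a manifold without boundary such that $\{\Phi\leq c_1\}$ is compact. Let $c$ be the infimum of $\max\Phi$ over a homotopy class of maps of the disk $D^m$ with fixed boundary values. If $\max_{\partial D^m}\Phi<c<c_1$, then $\Phi$ has a critical point with value $c$ and Morse index at most $m$.
\end{lemma}
This is standard. For Morse functions it follows from cellular approximation, and the general case follows by $C^2$ approximation. For $m=0$ the critical point is a minimum.

\section{Construction of multi-parameter families of surfaces}\label{sec:glue}

\subsection{Configurations}
The base surfaces of our doubles will range over a family of the following kind.

\begin{definition}\label{def:well}
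A \emph{well} is a smooth family $\Sigma_\eta$ of surfaces with unit normals, parametrized by a compact connected manifold $\mc N$ with possibly empty boundary, together with a smooth family of finite-dimensional spaces $\mc Z_\eta$ of smooth densities on $\Sigma_\eta$. Writing $L_\eta$ for the operator $L_0$ in Fermi coordinates about $\Sigma_\eta$, we require:
\begin{enumerate}
\item the mean curvature of $\Sigma_\eta$ lies in $\mc Z_\eta$, and the pairing between $T_\eta\mc N$ and $\mc Z_\eta$ given by normal velocities is nondegenerate;
\item $\lambda_1(L_\eta)<0$, and the quadratic form of $L_\eta$ is nondegenerate on $\mc Z_\eta^\perp$;
\item if $\partial\mc N\neq\emptyset$, then $|\Sigma_\eta|$ equals a constant $A_1$ on $\partial\mc N$ and is smaller in the interior.
\end{enumerate}
\end{definition}

We consider $k$ \emph{sheets}, which are copies of $\Sigma$ at heights $t_i$, and a space $\mc Z$ of densities on their disjoint union. There are two cases.
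\begin{itemize}
\item[(S)] The leaves have constant mean curvature, and $h_i=t_{i+1}-t_i>0$. The space $\mc Z$ is spanned by the $k$ densities $\phi\mu_{t_i}$, each supported on its own sheet.
\item[(D)] The coordinates are Fermi coordinates about a member $\Sigma_\eta$ of a well, $k=2$, $t_1=t_2=0$, and $\mc Z=\{(Z,Z):Z\in\mc Z_\eta\}$.
\end{itemize}
In both cases $(\partial_t\mu_{t_i})_i\in\mc Z$.

The sheets are joined by \emph{blocks}. A block $b$ consists of a model $\mc M(a_b)$ whose ends are assigned to consecutive sheets, a marked point $p_b\in\Sigma$, a height $s_b$, and a frame at $p_b$ if the model is not a catenoid. On the leaf at the mean height of its sheets, let $y$ be normal coordinates at $p_b$, and let $\phi_b$ be the value of $\phi$ at $p_b$. The parameter $\xi$ consists of the marked points and frames, together with the $t_i$ in case (S) and $\eta$ in case (D). The quantities $a_b$, $s_b$, and a function $v_i$ on each sheet, are to be given smooth functions of $\xi$.

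Each sheet and block has a small scale $\rho=\rho(\xi)$. In (D) there is a single scale. In (S) adjacent scales have ratio at most $2R$, for a fixed $R\geq100$. A \emph{weight} $\omega$ assigns a positive number to each sheet. It is constant in (D), and has adjacent ratios at most $R^{20}$ in (S). For a variation $\dot\xi$, let $|\dot\xi|_i$ be the largest speed of a marked point or frame on sheet $i$, plus $|\dot t_i|+|\dot h_i|/h_i$ in (S), or plus $|\dot\eta|$ in (D). Put
\[
\|\dot\xi\|_i=\max_jR^{-5|i-j|}|\dot\xi|_j .
\]

Fix a small $\delta>0$. We write $X\lesssim Y$ for $X\leq C\rho^{-C'\delta}Y$, where $C'$ is absolute and $C$ is independent of the numbers of sheets and blocks. A quantity attached to sheet $i$ is $\OO(Y)$ if its derivatives of order $m=0,1,2$ in the direction $\dot\xi$ are $\lesssim Y\|\dot\xi\|_i^m$. Let $r$ be the distance to the nearest marked point on a sheet, and $(|y|^2+|a_b|^2)^{1/2}$ on a block. Functions and densities are measured in the local H\"older norms of the metric $r^{-2}g$. To differentiate in $\xi$, we identify sheets by maps that preserve $y$ near each marked point. Put $r_*=\rho^{3/4}$. We assume the following.

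\begin{itemize}
\item[(H1)] The quantities $\rho$, $a_b$, and $s_b-t_i$ for the sheets $i$ of $b$, are $\OO(\rho)$. Moreover $|a_b|\gtrsim\rho$, and distinct marked points on a sheet are at distance $\gtrsim1$.
\item[(H2)] We have $v\perp\mc Z$, and $(L_{t_i}v_i)_i\in\mc Z$ away from the marked points. For $r\geq\rho$ we have $v_i=\OO(\rho)$ and, near $p_b$,
\[
t_i+v_i=s_b+\phi_b^{-1}\big(a_{b,i}\log|y|+\beta_i(a_b)\big)+\OO(\rho r).
\]
\item[(H3)] For each weight $\omega$ and each density $f$ supported in $\{r\geq\rho^{1/4}\}$ with $|f|\leq\omega$, there are $w,\dot a_b,\dot s_b$, linear in $f$ and of size $\lesssim\omega$ for $r\geq\rho$, with the following properties. We have $w\perp\mc Z$, and $Lw-f\in\mc Z$ away from the marked points. For $\rho\leq r\leq\rho^{1/4}$,
\[
\big|w_i-\dot s_b-\phi_b^{-1}\big(\dot a_{b,i}\log|y|+d\beta_i(\dot a_b)\big)\big|\lesssim r\rho^{-1/4}\omega .
\]
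\item[(H4)] Consider the graphs of $t_i+v_i$ over $\{r\geq r_*\}$, and the surfaces $\mc M(a_b)\cap\{|y|\leq2r_*\}$ placed by $z=\phi_b(t-s_b)$. Any two of these pieces are at vertical distance $\gtrsim\rho$, apart from an end and the sheet assigned to it.
\end{itemize}

\subsection{The reduced area}
\begin{proposition}\label{prop:glue}
Assume {\rm(H1)--(H4)}. If $\delta$ and then all scales are small enough, there is a smooth family of embedded surfaces $S_\xi$, diffeomorphic to the sheets joined by the blocks, with the following properties. The surface $S_\xi$ is minimal whenever $\xi$ is a critical point of $E(\xi)=|S_\xi|$, and
\begin{equation}\label{eq:E}
E=\sum_iA(t_i)+\sum_b\sum_i\Big(\pi\phi_b\,a_{b,i}\,t_i-\frac\pi2a_{b,i}^2\Big)+\sum_i\OO(\rho^{9/4}),
\end{equation}
where the last sum has one term for each sheet, at the scale of that sheet.
\end{proposition}

\begin{proof}
\noindent{\bf Step I: an approximate solution.}
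Join the pieces in (H4) by a cutoff on $\{r_*\leq r\leq2r_*\}$. By \eqref{eq:ends} and (H2), the two graphs being joined differ by $\OO(\rho^{5/4})$. We describe nearby surfaces by a displacement $w$ along a transverse line field. This field is vertical except on a part of each model of size comparable to $|a_b|$, where it is chosen compatibly with the symmetries of Section \ref{ss:models}.

Let $\mc E(w)$ be the first variation of area, viewed as a density. Let $\chi$ be a cutoff equal to $0$ for $r\leq2r_*$ and to $1$ for $r\geq3r_*$. Let $\mc Y$ be spanned by $\chi\mc Z$ and the $Z_\alpha$ of all blocks. Its dimension is the number of parameters. For some $Y_0\in\mc Y$,
\begin{equation}\label{eq:EL}
\mc E(w)=Y_0+\OO(\rho^{5/4})+\mc Lw+\mc Q(w),\qquad|\mc Q(w)-\mc Q(w')|\lesssim\rho^{-1}(|w|+|w'|)|w-w'|,
\end{equation}
where $\mc L$ is linear and self-adjoint. Indeed, on a block the metric differs from the Euclidean one by $\OO(r)$. So the mean curvature is $\OO(1)$ and $\mc E(0)=\OO(r_*^2)$ there. On a sheet, the terms of order at most one in $v$ lie in $\mc Z$, and the others are $\OO(\rho^2+\rho^3/r^2)$ by \eqref{eq:graph}. The cutoff contributes $\OO(\rho^{5/4})$. The bound on $\mc Q$ follows by rescaling to unit size, since $r\gtrsim\rho$.

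\medskip
\noindent{\bf Step II: the linear problem.}
We claim that for $|f|\leq\omega$ there is a unique $w\perp\mc Y$ with $\mc Lw-f\in\mc Y$, and that $|w|\lesssim\omega$. Up to coefficients $\lesssim\rho^{1/4}$, the operator $\mc L$ agrees with the Jacobi operator of the model on $\{r\leq2\rho^{1/4}\}$, and with $L_{t_i}$ on $\{r\geq r_*\}$.

First solve on each model by \eqref{eq:modellinear}, and cut off the solution on $\{\rho^{1/4}\leq r\leq2\rho^{1/4}\}$. Up to an error $\lesssim\rho^{1/4}\omega$, what remains of $f$ is supported in $\{r\geq\rho^{1/4}\}$ and is $\lesssim\omega$. Apply (H3) to it. On $\{r_*\leq r\leq2r_*\}$, join the result to the Jacobi field of the model determined by $(\dot a_b,\dot s_b)$. The two differ there by $\lesssim\rho^{1/4}\omega$.

The sum of the two functions so constructed is orthogonal to the $Z_\alpha$. A correction of size $\lesssim\rho^{1/4}\omega$ makes it orthogonal to $\chi\mc Z$. It then solves the equation up to an error $\lesssim\rho^{1/4}\omega$, and a Neumann series gives an exact solution. Uniqueness follows because the problem has Fredholm index zero.

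\medskip
\noindent{\bf Step III: the surfaces $S_\xi$.}
By \eqref{eq:EL} and the contraction principle, there is a unique $w\perp\mc Y$ with $|w|\lesssim\rho^{5/4}$ and $\mc E(w)\in\mc Y$. It depends smoothly on $\xi$. Differentiate the equation $m=1,2$ times, and use Step II with the weights $\rho^{5/4}\|\dot\xi\|_i^m$. This gives $w=\OO(\rho^{5/4})$. The resulting surface $S_\xi$ is embedded by (H4).

\medskip
\noindent{\bf Step IV: the area.}
Since $w\perp Y_0$, the displacement changes the area by $\int_0^1\langle\mc E(sw)-Y_0,w\rangle\,ds$, which is $\OO(\rho^{5/2})$ on each sheet. Split the approximate solution along $|y|=r_*$. The inner parts have area \eqref{eq:modelarea}, with $r=r_*$, up to $\OO(r_*^3)=\OO(\rho^{9/4})$.

On the outer parts use \eqref{eq:graph}. The cutoff and the higher order terms contribute $\OO(\rho^{9/4})$. The zeroth order term is $A(t_i)$ minus $\pi r_*^2+\OO(\rho^{5/2})$ for each removed disk. The first order terms sum to minus their integrals over the removed disks, because $v\perp\mc Z$. These integrals are $\OO(\rho^{5/2})$. Integrate the quadratic term by parts. The interior integral is negligible for the same reason, and by (H2) each boundary circle contributes
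\[
-\pi\phi_ba_{b,i}(s_b-t_i)-\pi a_{b,i}(a_{b,i}\log r_*+\beta_i)+\OO(\rho^{9/4}).
\]
Summing and using $\sum_ia_{b,i}=0$ gives \eqref{eq:E}.

\medskip
\noindent{\bf Step V: critical points.}
We have $dE(\dot\xi)=\langle\mc E(w),\dot u\rangle$, where $\dot u$ is the velocity of $S_\xi$ and $\mc E(w)\in\mc Y$. So it suffices to show that $\dot u\perp\mc Y$ forces $\dot\xi=0$. Suppose instead that $\max_i|\dot\xi|_i=1$.

In (D), pairing with $\chi\mc Z$ gives $|\dot\eta|\lesssim\rho$ by Definition \ref{def:well}(1). In (S) it gives $|\dot t_i|\lesssim\rho^{5/4}$, because $v\perp\mc Z$ for all $\xi$. Hence $|\dot h_i|/h_i\lesssim\rho^{1/4}$. In both cases, pairing with the $Z_\alpha$ then gives $|\dot p_b|\lesssim\rho$, and shows that the angular speed of each frame is $\lesssim\rho^{1/4}$. This is a contradiction.
\end{proof}

\section{Stacks near a crest}\label{sec:stack}

In this section we prove Theorem B. Until Section \ref{ss:others} we assume that $P\neq M$ and that $P$ has no one-sided leaf. We identify $P$ with a point or a compact interval of heights, and put $V=A_0-A\geq0$.

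\subsection{Area of a stack}
Gap $i$ lies between sheets $i$ and $i+1$. If $n\geq1$, the gaps $j$ and $j+1$, with $j=\lfloor k/4\rfloor$, are spanned by one block of genus $n$, called the \emph{handle}. Every other gap is spanned by one catenoid. Number the blocks consecutively, let $b(i)$ be the block in gap $i$, and put
\[
\hat h_b=\sum_{b(i)=b}h_i,\qquad\Lambda_b=|\log\hat h_b|,\qquad\rho_b=\hat h_b/\Lambda_b .
\]
Let $d_b$ be the distance from $p_b$ to $p_{b+1}$ on their common sheet. We require $d_b\geq\rho_b^\delta$ and
\begin{equation}\label{eq:constraints}
\hat h_b\leq h_*,\qquad R^{-1}\leq\hat h_{b+1}/\hat h_b\leq R,\qquad(1+\theta)^{-1}\leq h_j/h_{j+1}\leq1+\theta,
\end{equation}
where the last condition is omitted if $n=0$. The constants $\theta$, $R$, $\delta$, $h_*$ are chosen in this order. All but $R$ are small. We omit the indices of $h,\rho,\Lambda$ in local estimates.

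Since $q_t=0$ on $P$, the operator $L_t$ is positive on $(\phi\mu_t)^\perp$ for $t$ near $P$. Let $G_t$ be its Green function there, and let $\Gamma_b$ be the constant term of the Green function at $p_b$ in the coordinates $y$. Given fluxes $F_1,\dots,F_{k-1}>0$, and $F_0=F_k=0$, set
\[
v_i=F_i\,G_{t_i}(\cdot,p_{b(i)})-F_{i-1}\,G_{t_i}(\cdot,p_{b(i-1)}).
\]
Let $2\pi\phi_ba_b$ equal $(-F_i,F_i)$ for a catenoid, and $(-F_j,F_j-F_{j+1},F_{j+1})$ for the handle. Then the logarithmic terms in (H2) match. By \eqref{eq:B}, the constant terms match for some $s_b$ exactly when $F$ is a critical point of
\[
\mc G(F)=\sum_iF_ih_i-\sum_b\big(2\pi B(a_b)+2\pi^2\phi_b^2\Gamma_b|a_b|^2\big)+\sum_{b(i-1)\neq b(i)}F_{i-1}F_i\,G_{t_i}(p_{b(i-1)},p_{b(i)}).
\]

Let $\mathbf M_0$ be the block diagonal matrix with blocks $\Lambda_b(2\pi\phi_b^2)^{-1}\mathbf C_b$, where $\mathbf C_b=(2)$ for a catenoid and $\mathbf C_b=\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)$ for the handle. For $F\asymp\rho$ we have
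\[
\partial_F\mc G=h-\mathbf M_0F+O(\delta\Lambda\rho),\qquad\mathbf M:=-\partial_F^2\mc G=\mathbf M_0+O(\delta\Lambda),
\]
and $\mathbf M$ is tridiagonal. So for small $\delta$ the contraction principle gives a critical point
\begin{equation}\label{eq:F}
F=\mathbf M_0^{-1}h+O(\delta\rho),
\end{equation}
and $\mathbf M^{-1}=O(1/\Lambda)$ in the supremum norm with any weight. Differentiating the equation for $F$ gives (H1) and (H2). For (H3), add to $G_{t_i}f$ a function of the same form as $v_i$. The matching conditions are then a linear system with matrix $\mathbf M$.

Finally, \eqref{eq:F} shows that over $\{r\geq r_*\}$ consecutive graphs differ by at least $h_i/5$, and that graph $i$ stays strictly between the heights $t_{i-1}$ and $t_{i+1}$. Each block stays between the heights of its extreme sheets, with a margin comparable to $h$. This gives (H4).

The critical value of $\mc G$ is $\frac12\sum F_ih_i-\frac\pi2\sum|a_b|^2$, which is the second sum in \eqref{eq:E}.

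\begin{lemma}\label{lem:K}
We have $E=kA_0-\sum V(t_i)+\mc K$, where $\mc K\asymp\sum\hat h_b\rho_b$. With the marked points and the frame fixed,
\[
d\mc K=\sum e_i\,dt_i+\sum T_i\,dh_i,\qquad|e_i|\leq Ch\rho,\qquad T_i=F_i+O(\rho^{9/8}).
\]
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:E} and \eqref{eq:F}. The critical value of $\mc G$ has derivative $F_i$ in $h_i$. Its remaining dependence on $t_i$, through $\phi_b$, $\Gamma_b$ and $G_{t_i}$, has derivative $O(\rho^2\Lambda)=O(h\rho)$. Summing a geometric series, we see that the differential of the last term in \eqref{eq:E} is bounded by $C\sum_i\rho^{17/8}(|\dot t_i|+|\dot h_i|/h_i)$. By the Hahn--Banach theorem it extends, with the same bound, to independent variables $\dot t_i$ and $\dot h_i$.
\end{proof}

In particular $C_0^{-1}\rho_{b(i)}\leq T_i\leq C_0\rho_{b(i)}$, where $C_0\geq1$ depends only on $\phi$. We take $R=100C_0^2$.

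\subsection{The min-max point}\label{ss:minmax}
Let $I_\eps$ be the closure of the component of $\{V<\eps\}$ containing $P$, and let $\ell_\eps$ be its length. These intervals shrink to $P$. Since $V\geq0$ and $V''=0$ on $P$, we have $V\leq C\dist(\cdot,P)^4$, so $\ell_\eps\geq c\eps^{1/4}$. Interpolating between $\sup|V|$ and $\sup|V^{(100)}|$ gives
\begin{equation}\label{eq:interp}
\sup_{I_\eps}|V^{(m)}|\leq C\eps\,\min(\ell_\eps,\eps^{0.01})^{-m}\quad(m=1,2),\qquad\text{so}\qquad\ell_\eps\sup_{I_\eps}|V'|\leq C\eps^{0.99}.
\end{equation}
As $\ell_\eps$ is nondecreasing, every large $k$ can be written as $k=\ell_\eps\eps^{-2/3}$, with $\eps\to0$ as $k\to\infty$. Put $\ell=\ell_\eps$ and $\eps_0=\eps^{1.1}$. From now on $o(1)$ refers to $k\to\infty$.

On $I_\eps$ let $\tV=\eps\,\vartheta(V/\eps)$. Here $\vartheta$ is a fixed smooth function with $\vartheta(s)=s$ for $s\leq\frac12$, $0<\vartheta'\leq1$ on $[0,1)$, and $\vartheta'(1)=0$. By \eqref{eq:interp},
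\begin{equation}\label{eq:V2}
\ell\sup|\tV''|\leq C\eps^{3/4},\qquad k\sup|\tV''|=o(1).
\end{equation}
Let $[t_-,t_+]\subset I_\eps$ be the smallest interval containing $I_{\eps_0}$ with $\tV'(t_\pm)=0$. Then $\tV$ is monotone and at least $\eps_0$ on each component of $[t_-,t_+]\setminus I_{\eps_0}$.

Let $\mc P$ be the compact convex polytope of heights defined by \eqref{eq:constraints} and
\[
t_1\geq t_-,\qquad t_k\leq t_+,\qquad t_k-t_1\geq k^{-4}.
\]
On $\mc P$ we have $\Lambda_b\leq Ck$. Fix an integer $m_0\geq6/\delta$, let $\Psi(s)=\max(s-1,0)^{m_0}$, and put
\[
\Phi=\mc K-\sum_i\tV(t_i)+\sum_b\rho_b^2\,\Psi\big(\rho_b^{\delta/2}/d_b\big).
\]
Note that $\sum\tV(t_i)\leq k\eps=o(1)$, and that $\Phi>1$ if some $d_b$ equals $\rho_b^\delta$.

\begin{lemma}\label{lem:KKT}
There is a parameter $\xi$ with $t\in\mc P$ and $k^{-7}\leq\Phi(\xi)\leq C\ell^2/k$ such that:
\begin{enumerate}
\item $d\Phi(t'-t)\geq0$ for all $t'\in\mc P$;
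\item as a function of the marked points and the frame, $\Phi$ is critical at $\xi$ with index at most $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D$ be the triangle of pairs $(t_1,t_k)$ in $I_{\eps_0/2}$ with $t_k-t_1\geq2k^{-4}$. Over $D$ take equally spaced heights, and marked points alternating between two fixed points. On this family $\Phi\leq\mc K\leq C\ell^2/k=C\ell\eps^{2/3}$.

On the side $t_k-t_1=2k^{-4}$ we have $\Phi\leq Ck^{-8}$. On the other two sides, \eqref{eq:interp} shows that at least $ck\eps_0^{0.01}$ sheets have $V\geq\eps_0/4$. So $\sum\tV(t_i)\geq\ell\eps^{0.45}$ and $\Phi<0$ there.

Fix $t_*\in P$. By degree theory, every family with the same boundary values contains a stack with $(t_1,t_k)=(t_*-k^{-2},t_*+k^{-2})$. Some gap of this stack is at least $k^{-3}$, so
\[
\Phi\geq ck^{-6}/\log k-Ck^{-7}\geq k^{-7}.
\]

Write $\mc P=\bigcap\{l_\alpha\geq0\}$ with affine functions $l_\alpha\leq1$. Apply Lemma \ref{lem:mm} to $\Phi-\nu\sum\log l_\alpha$ for small $\nu>0$. At the resulting critical point,
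\[
d\Phi(t'-t)=\nu\sum_\alpha\big(l_\alpha(t')/l_\alpha(t)-1\big)\qquad\text{for all }t'\in\mc P .
\]
Taking for $t'$ a fixed interior point shows that $\nu/l_\alpha(t)$ is bounded. Hence $\nu\sum\log l_\alpha(t)\to0$ as $\nu\to0$, and a limit point has the stated properties.
\end{proof}

\subsection{Removing the constraints}
Fix $\xi$ as in Lemma \ref{lem:KKT}. The bounds on $\Phi$ give $\max h_i=o(1)$ and $t_k-t_1>k^{-4}$.

\begin{lemma}\label{lem:apart}
We have $d_b>\rho_b^{\delta/2}$ for all $b$.
\end{lemma}
\begin{proof}
Let $i$ be the sheet shared by $b$ and $b+1$. Freeze $\kappa_b=F_{i-1}F_i/(2\pi\phi_b^2)\asymp\rho_b^2$ at its value at $\xi$, and put
\[
U_b(d)=\kappa_b\log(1/d)+\rho_b^2\Psi(\rho_b^{\delta/2}/d),\qquad f_b=-U_b'(d_b).
\]
Then $f_b\geq\kappa_b/d_b$ and $0\leq U_b''(d_b)\leq Cf_b/d_b$. By the form of $\mc G$ and \eqref{eq:E}, the gradient of $\Phi$ in $p_b$ equals that of $U_{b-1}(d_{b-1})+U_b(d_b)$ up to $O(\rho^2\Lambda)$. Here a term whose distance is not small is absorbed in the error. So the two forces at $p_b$ cancel up to $O(\rho^2\Lambda)$.

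Suppose that $d_b\leq\rho_b^{\delta/2}$, so that $f_b\gg\rho^2\Lambda$. Follow the chain of marked points from this link for ten steps, in a direction that avoids the handle. By the balance of forces, the chain does not end during these steps, the forces agree up to factors $1+o(1)$, and consecutive links meet at angles $\pi-o(1)$. Since $-d\,U_b'(d)$ is nonincreasing and the scales are comparable, the lengths of these links are all comparable to one number $d\leq C\rho^{\delta/2}$.

Choose three of the intermediate points, no two of them adjacent, and move each perpendicularly to one of its links. For a unit speed, the second derivative of the two terms $U$ at such a point $p_{b'}$ is
\[
-(1+o(1))\big(f_{b'-1}/d_{b'-1}+f_{b'}/d_{b'}\big)\leq-c\rho^2/d^2 .
\]
All other contributions to the Hessian in these three variables are $O(\rho^2/(\Lambda d^2))$. This includes the term $\mc G_{pF}\mathbf M^{-1}\mc G_{Fp}$ that comes from the variation of $F$, since $\mc G_{pF}=O(\rho/d)$. Hence the index is at least $3$, a contradiction.
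\end{proof}

Thus the penalty term vanishes near $\xi$. Put $\sigma_i=e_i-\tV'(t_i)$ and $\tau(i)=\sigma_1+\dots+\sigma_i$, with $\tau(0)=0$, and extend $\tau$ piecewise linearly. By \eqref{eq:V2} and $\Lambda\leq Ck$,
\begin{equation}\label{eq:affine}
\sigma_{i+1}-\sigma_i=o(\rho).
\end{equation}

\begin{lemma}\label{lem:interior}
The point $t$ lies in the interior of $\mc P$.
\end{lemma}
\begin{proof}
If adjacent blocks satisfy $\hat h_{b'}=R\hat h_b$, call $b$ \emph{short} and $b'$ \emph{tall}. Let $x_b$ be the mean of the indices of the gaps of $b$, weighted by the $h_i$. Dilate the gaps of $b$, keeping the sheets above $b$ fixed. The derivative of $\Phi$ is $\sum_{b(i)=b}h_i(T_i-\tau(i))$. So Lemma \ref{lem:KKT}(1) gives
\begin{equation}\label{eq:KKT}
\tau(x_b)\geq\rho_b/C_0\ \text{ if $b$ is not short},\qquad\tau(x_b)\leq C_0\rho_b\ \text{ if $b$ is not tall and }t_1>t_- .
\end{equation}
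Starting from any block $b$, pass repeatedly to a neighbor that is $R$ times as high, until a block $b^*$ that is not short is reached. The scales grow geometrically along the way. Hence \eqref{eq:affine} gives
\begin{equation}\label{eq:rise}
\rho_{b^*}/C_0\leq\tau(x_{b^*})=\tau(x_b)+\tau'(x_b)(x_{b^*}-x_b)+o(\rho_{b^*}).
\end{equation}
If $t_1=t_-$, then $\sigma_1=o(\rho)$, and \eqref{eq:rise} fails for the first block. So $t_1>t_-$, and symmetrically $t_k<t_+$. Translating the whole stack now gives $\tau(k)=0$.

Suppose that some block is short, and let $b$ be a short block of least height. Then $b$ is not tall. By symmetry assume $b^*=b+m$ with $m\geq1$. Since $\rho_{b^*}\geq R^m\rho_b$ and $x_{b^*}-x_b\leq2m$, it follows from \eqref{eq:KKT} and \eqref{eq:rise} that $\tau'(x_b)\geq10C_0\rho_b$. If $b$ is the first block, this contradicts $\tau(0)=0$. Otherwise it gives $\tau(x_{b-1})<0<\tau'(x_{b-1})$. As $b$ is not tall, we have $(b-1)^*\leq b-1$, and \eqref{eq:rise} fails for $b-1$. So no block is short.

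By \eqref{eq:KKT} we now have $0<\tau(x_b)\leq C_0\rho_b$ for all $b$. On every window of bounded length about the handle, $\tau$ is affine up to $o(\rho)$. Positivity therefore forces $\sigma_{j+1}=o(\rho)$. If $h_j=(1+\theta)h_{j+1}$, then $T_j-T_{j+1}\geq c\theta\rho$ by \eqref{eq:F}, since $\delta\ll\theta$. Lowering sheet $j+1$ would then decrease $\Phi$, contrary to Lemma \ref{lem:KKT}(1). The opposite equality is excluded in the same way.
\end{proof}

Hence $\xi$ is a critical point of $\Phi$. With $T_0=T_k=0$, this gives
\begin{equation}\label{eq:pendulum}
T_i-T_{i-1}=-\tV'(t_i)+O(h\rho).
\end{equation}

\begin{lemma}\label{lem:inside}
We have $\tV(t_i)=o(\eps)$ for all $i$.
\end{lemma}
\begin{proof}
Since $T\asymp\rho\leq h$, equation \eqref{eq:pendulum} gives
\begin{equation}\label{eq:gronwall}
|T_i^2-T_{i-1}^2|\leq Ch|\tV'(t_i)|+Ch(T_i^2+T_{i-1}^2).
\end{equation}
We have $\sum h_i\leq\ell\leq C$. So Gronwall's inequality and \eqref{eq:interp} give $T_i^2\leq C\eps^{0.99}$, and hence $\mc K\leq\ell\eps^{0.49}=o(k\eps_0)$. Because $\Phi>0$, all but $o(k)$ of the heights lie in $I_{\eps_0}$. Therefore some gap inside $I_{\eps_0}$ has $h_i\leq C\ell/k=C\eps^{2/3}$.

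Apply \eqref{eq:gronwall} again, starting from this gap and using \eqref{eq:interp} on $I_{\eps_0}$. If $t_m$ is the last height in $I_{\eps_0}$, we obtain $T_m^2\leq C\eps^{4/3}+C\eps_0^{0.99}$. So $T_m\leq\eps^{0.54}$.

For $i>m$ we have $\tV'(t_i)\geq0$. Hence \eqref{eq:pendulum} gives $T_i\leq CT_m$ and $\sum_{i>m}\tV'(t_i)\leq CT_m$. In particular $h_i\leq\eps^{0.53}$ for $i\geq m$. By \eqref{eq:V2},
\[
\tV(t_k)\leq\eps_0+\eps^{0.53}\Big(\sum_{i>m}\tV'(t_i)+\ell\sup|\tV''|\Big)=o(\eps).
\]
The same argument applies to $t_1$, and $\tV$ is monotone on each side of $I_{\eps_0}$.
\end{proof}

Thus $\Phi=E-kA_0$ near $\xi$, and $S_\xi$ is minimal by Proposition \ref{prop:glue}. It has genus $k\mk h+n$ and area $kA_0+o(1)$. It lies within distance $o(1)$ of $P$. It is two-sided, as one sees by coloring the gaps alternately. This proves Theorem B in the present case.

\subsection{One-sided leaves and minimal foliations}\label{ss:others}
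In the remaining cases, a neighborhood of $P$ is the quotient of a region $\Sigma\times I$ by a group of isometries that preserves the foliation. If $P\neq M$, the group is generated by one reflection $(x,t)\mapsto(\iota x,-t)$, where $\iota$ has no fixed point. If $P=M$, then $I=\mb R$, $V\equiv0$, and the group is infinite cyclic or dihedral. We carry out the construction in the quotient and describe it by its invariant lift.

We place each one-sided leaf in the middle of a gap. That gap is spanned by two catenoids, at $p$ and $\iota p$, each carrying half of its flux. They project to a single block. For such a gap, $G(\cdot,p)$ is replaced by $\frac12(G(\cdot,p)+G(\cdot,\iota p))$, the entry of $\mathbf C_b$ is $1$, and distances are measured to $\{p,\iota p\}$. Since $\dist(p,\iota p)$ is bounded below, the estimates leading to Lemma \ref{lem:K} are unchanged. We use one handle in the quotient, placed far from these gaps and from the end of the stack. In Lemma \ref{lem:apart} we follow the chain in a direction that also avoids these gaps. The coefficients in Lemma \ref{lem:K} can be taken equivariant. By averaging, the inequality of Lemma \ref{lem:KKT}(1) for the form $\sum\sigma_idt_i+\sum T_idh_i$ then extends to variations that are not invariant under reflections.

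If $P\neq M$, restrict the triangle $D$ to the segment $t_1=-t_k$ and take $t_*=0$. The rest of the proof is the same.

If $P=M$, impose only \eqref{eq:constraints} on the heights, and minimize $\Phi$. Equally spaced sheets show that the minimum is $O(1/k)$. So $\max h_i=o(1)$, and Lemma \ref{lem:apart} applies. The sum of the gaps in a period is fixed. After adding its Lagrange multiplier to $\tau$, the inequalities \eqref{eq:KKT} hold. Now $\sigma_i=e_i=o(\rho)$ for all $i$. This contradicts the bound $\tau'(x_b)\geq10C_0\rho_b$ that a short block would give, and it excludes equality at the handle as before. So the minimum is an interior critical point of $E$.

Let the quotient have an even number $k$ of sheets. The alternating coloring of the gaps descends, so the minimal surface is two-sided and hence orientable. Each one-sided leaf adds one to the genus, as does closing the chain in the cyclic case. The genus is therefore $k\mk h+n+\mk e$. This completes the proof of Theorem B. \qed

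\section{Doubles over a well}\label{sec:double}

\begin{theorem}\label{thm:double}
Suppose that $M$ contains a well of surfaces of genus $\mk h$. Then for every large $N$ it contains a two-sided minimal surface of genus $2\mk h+N-1$ and area at most $2\max_{\mc N}|\Sigma_\eta|$.
\end{theorem}

\subsection{Gap functions}
Let $\kappa>0$ be a small constant, fixed before $N$, and put $d_0=N^{-10}$. Write $L=L_\eta=-\Delta+q$. Let $p_1,\dots,p_N\in\Sigma_\eta$ have mutual distances $d_{ij}>d_0$, and let $B_i=B(p_i,d_0/8)$. A \emph{gap function} is a function $v$, positive outside $\bigcup B_i$, such that for some $\rho_i>0$
\begin{equation}\label{eq:gap}
Lv=-2\pi\sum\rho_i\delta_{p_i},\qquad v=\rho_i\log(2r/\rho_i)+o(1)\ \text{ at }p_i,\qquad\Theta:=\pi\sum\rho_i^2<e^{-\kappa N}.
\end{equation}
Put $\rho=\Theta^{1/2}$ and $\Lambda=\log(1/\rho)>\kappa N/2$.

There is a finite-dimensional form of \eqref{eq:gap}. Let $\varphi_1,\dots,\varphi_J$ be the orthonormal eigenfunctions of $L$ whose eigenvalues $\lambda_l$ lie below a threshold in $[1,2]$. Locally in $\eta$, the threshold is chosen away from the spectrum. Let $G$ be the Green function on their orthogonal complement. Put $G_{ij}=G(p_i,p_j)$, and let $G_{ii}$ be the constant term at $p_i$. Write $v=\sum u_l\varphi_l-2\pi\sum\rho_jG(\cdot,p_j)$. The two equations in \eqref{eq:gap} say that $(\rho_i,u_l)$ is a critical point of
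\[
\mc J=2\pi\sum_i\rho_i^2\Big(\log\frac2{\rho_i}+\frac12\Big)+4\pi^2\sum_{i,j}\rho_i\rho_jG_{ij}-4\pi\sum_{i,l}\rho_iu_l\varphi_l(p_i)-\sum_l\lambda_lu_l^2 .
\]
By Euler's identity, the critical value is $\Theta$.

\begin{lemma}\label{lem:gap}
Every gap function satisfies $\rho_i/\rho_j=N^{o(1)}$ and $\Lambda\leq CN/|\lambda_1|$. The linearization of \eqref{eq:gap} has an inverse of norm at most $N^C$. The sheets $(-v,v)$, joined by catenoids of waist $\rho_i$ at height $0$, satisfy {\rm(H1)--(H4)}.
\end{lemma}
\begin{proof}
Let $g_i=\frac1{2\pi}\log(r_i/r)+o(1)$ be the Dirichlet Green function of $L$ on $B_i$ with pole $p_i$, so that $r_i\asymp d_0$. Let $m_i$ be the corresponding harmonic measure on $\partial B_i$. Put $\Lambda_i=\log(2r_i/\rho_i)\geq\kappa N/3$ and $\bar v=v+2\pi\sum\rho_ig_i$. Then \eqref{eq:gap} becomes
\begin{equation}\label{eq:smear}
L\bar v=-2\pi\sum\rho_im_i,\qquad m_i(\bar v)=\rho_i\Lambda_i .
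\end{equation}
On $4B_i$, the function $v$ is a nonnegative solution of $L\hat v=0$ minus $2\pi\rho_i$ times the Green function of $4B_i$, and $\hat v(p_i)=\rho_i(\Lambda_i+O(1))$. By Harnack's inequality, $\bar v\asymp\rho_i\Lambda_i$ on $2B_i$, and $v\geq c\rho_i\Lambda_i$ on $B_i\cap\{r\geq\rho_i^{4/5}\}$. This argument needs only $v\geq0$ outside $\bigcup B_i$, so positivity persists in limits.

Dividing \eqref{eq:smear} by $\bar v$ and integrating gives $\int|\nabla\log\bar v|^2\leq C/\kappa$. Thus the averages of $\log\bar v$ over disks of radius $d_0/8$ differ by $O(\sqrt{\kappa^{-1}\log N})$. With Harnack's inequality at this scale, $\max\bar v/\min\bar v=N^{o(1)}$. This proves the first claim, and $\Lambda_i=\Lambda+O(\log N)$.

The linearization of \eqref{eq:smear} has the quadratic form
\[
Q(w)=\int\big(|\nabla w|^2+qw^2\big)+2\pi\sum\frac{m_i(w)^2}{\Lambda_i-1}.
\]
Write $w=\bar v\psi$. Let $\psi_i$ and $\mathrm{Var}_i$ be the mean and variance of $\psi$ for the probability measure $\bar vm_i/(\rho_i\Lambda_i)$. The trace inequality gives $\mathrm{Var}_i\leq C\int_{B_i}|\nabla\psi|^2$. Hence
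\[
Q(w)=\int\bar v^2|\nabla\psi|^2+2\pi\sum\rho_i^2\Lambda_i\Big(\frac{\psi_i^2}{\Lambda_i-1}-\mathrm{Var}_i\Big)\geq\frac12\int\bar v^2|\nabla\psi|^2+\sum\rho_i^2\psi_i^2 .
\]
So $Q$ is positive definite, and $Q(\varphi_1)>0$ gives $\Lambda\leq CN/|\lambda_1|$. The same inequality then gives $Q(w)\geq N^{-C}\|w\|_{H^1}^2$, which bounds the inverse.

Powers of $N$ are $\lesssim1$. So (H1) and (H2) follow by differentiating the critical point equation of $\mc J$, and (H4) follows from the lower bound for $v$. For (H3), split $f$ into its even and odd parts with respect to the two sheets. The even part is solved without singularities, by Definition \ref{def:well}(2). For the odd part, first subtract the solution of $(L+C)w=f$, which is $\lesssim\omega$. Then use the coercivity of $Q$ for the remaining source and matching errors.
\end{proof}

\begin{lemma}\label{lem:exist}
Let $\eta:D^m\to\mc N$ be continuous. There is $c_1>0$ such that, for $\kappa\leq c_1$ and large $N$, this map lifts to a continuous family of gap functions with $\Lambda\geq c_1N$ and $d_{ij}\geq c_1N^{-1/2}$.
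\end{lemma}
\begin{proof}
Trivialize the family of surfaces over $D^m$, and choose $N$ points that are $cN^{-1/2}$-separated and $CN^{-1/2}$-dense. We deform $L$ through $L^s=L+s|\lambda_1|$, $0\leq s\leq1$. Substitute $\rho_i=2e^{-1/\gamma}\tilde\rho_i$ and $v=2\gamma^{-1}e^{-1/\gamma}\tilde v$, with $\int\tilde v\varphi_1=1$. The equations become
\[
L^s\tilde v=-2\pi\gamma\sum\tilde\rho_i\delta_{p_i},\qquad\tilde v=\tilde\rho_i\big(1+\gamma\log(r/\tilde\rho_i)\big)+o(1)\ \text{ at }p_i .
\]
At $\gamma=0$ they have the nondegenerate solution $s=1$, $\tilde v=\varphi_1>0$, $\tilde\rho_i=\varphi_1(p_i)$. The implicit function theorem gives solutions for small $\gamma>0$. Pairing with $\varphi_1$ shows that $ds/d\gamma<0$. So we have a continuous family of gap functions for $s$ slightly less than $1$.

For our points, the Poincar\'e inequality on disks of radius $CN^{-1/2}$ gives
\[
\int\bar v^2\leq\frac CN\sum m_i(\bar v)^2+\frac{C\log N}N\int|\nabla\bar v|^2 .
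\]
Multiplying \eqref{eq:smear}, for $L^s$, by $\bar v$ then gives $0\geq(1/\Lambda-C/N)\sum m_i(\bar v)^2$. Hence $\Lambda\geq c_1N$, with $c_1$ independent of $\kappa$ and $s$. The proof of Lemma \ref{lem:gap} applies to $L^s$. It gives nondegeneracy and, for $s$ away from $1$, compactness. So the family can be continued to $s=0$.
\end{proof}

\subsection{Critical points of bounded index}
By Lemma \ref{lem:gap}, the triples $(\eta,p,v)$ form a manifold with local coordinates $(\eta,p)$. On it Proposition \ref{prop:glue} gives
\[
E=2|\Sigma_\eta|-\Theta+\OO(\rho^{9/4}).
\]
Let $\Psi:[0,1)\to[0,\infty)$ now be smooth and convex, vanish on $[0,\frac12]$, and tend to infinity at $1$. The function
\[
\Phi=-E+\Psi(e^{\kappa N}\Theta)+\sum_{i<j}\Psi(d_0/d_{ij})
\]
has compact sublevel sets.

\begin{lemma}\label{lem:spread}
Given $m$, there is $c_2>0$, independent of $\kappa$, with the following property for large $N$. If $\Phi$ is critical in $p$ with index at most $m$, then $d_{ij}>2d_0$ for all $i\neq j$, and $\Lambda\geq c_2N$.
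\end{lemma}
\begin{proof}
Suppose that a closest pair has $d_{ij}\leq2d_0$. Move all points along the gradient of $(d_0^2+\dist(\cdot,p_i)^2)^{1/2}$, cut off outside a fixed ball on which this function is convex. Then $\dot d_{ij}\geq\frac12$, and $\dot d_{ab}\geq-Cd_{ab}$ for every pair at small distance. The pair $i,j$ has the largest penalty force, so the last sum in $\Phi$ does not increase. Moreover, $G+\frac1{2\pi}\log\dist$ is $C^1$ near the diagonal, and $|u_l|\leq N^2\rho$. So
\[
\dot\Theta=\mc J_p\dot p\leq-c\rho_i\rho_j/d_0+CN^3\Theta\leq-\Theta .
\]
This dominates the derivative of the error $\OO(\rho^{9/4})$. Hence $\dot\Phi<0$, a contradiction.

We turn to the second claim, and use the variables $\zeta_i=\rho_i\dot p_i$. By the index bound, $\Hess_p\Theta\geq-|\zeta|^2$ on a subspace of codimension at most $m+1$. Writing $z=(\rho_i,u_l)$, we have
\[
\Hess_p\Theta=\mc J_{pp}-\mc J_{pz}\mc J_{zz}^{-1}\mc J_{zp}.
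\]
The matrix $\iint G\,dm_i\,dm_j$ is positive semidefinite. Its entries are $G_{ij}+O(d_0)$ off the diagonal and $O(\log N)$ on it. So the Hessian of $\mc J$ in the $\rho_i$ is positive definite, and $\mc J_{zz}$ has at most $J$ negative eigenvalues. Therefore $\mc J_{pp}\geq-|\zeta|^2$ on a subspace of codimension at most $m+1+J$.

Use the complex structure of $\Sigma_\eta$ to write $\mc J_{pp}(\zeta)=\mathbf H(\zeta)+\operatorname{Re}\mathbf B(\zeta,\zeta)$, with $\mathbf H$ Hermitian and $\mathbf B$ complex bilinear. The function $\mc J$ depends on $p_i$ through $-4\pi\rho_iv^i(p_i)+4\pi^2\rho_i^2G_{ii}$, where $v^i=v+2\pi\rho_iG(\cdot,p_i)$. Near $p_i$ we have $Lv^i=O(\rho_i)$, and $v^i(p_i)=O(\rho_i\Lambda)$. So $|\mathbf H_{ii}|\leq C\Lambda$. In a conformal coordinate, $\log|x-x'|$ is pluriharmonic. Hence for $i\neq j$,
\begin{equation}\label{eq:HB}
|\mathbf H_{ij}|\leq C\log N,\qquad c\,d_{ij}^{-2}-C\log N\leq|\mathbf B_{ij}|\leq Cd_{ij}^{-2}.
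\end{equation}
The off-diagonal part of $\mathbf H$ has Hilbert--Schmidt norm $O(N\log N)$. So it has $O(\kappa^{-2}\log^2N)$ eigenvalues larger than $\Lambda$. Apply the lower bound for $\mc J_{pp}$ to $e^{\sqrt{-1}\,\alpha}\zeta$ for all real $\alpha$. We obtain $|\mathbf B(\zeta,\zeta)|\leq C\Lambda|\zeta|^2$ on a complex subspace of codimension $O(\kappa^{-2}\log^2N)$. Thus $\mathbf B$, and each submatrix of $\mathbf B$, has $O(\kappa^{-2}\log^2N)$ singular values larger than $C\Lambda$.

At least half of the points have a neighbor within distance $CN^{-1/2}$. So for some $d\leq CN^{-1/2}$, at least $cN/\log N$ points have their nearest neighbor at distance in $[d/2,d]$. These points are $d/2$-separated. We can therefore select $N'=\lceil\log^3N\rceil$ of them that are $N'd$-separated. Take the submatrix of $\mathbf B$ whose rows correspond to the selected points and whose columns correspond to their nearest neighbors. By \eqref{eq:HB}, its diagonal entries have size at least $cd^{-2}$, and the others at most $C(N'd)^{-2}$. So all of its $N'$ singular values are at least $cd^{-2}\geq cN$. It follows that $C\Lambda\geq cN$.
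\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:double}]
Suppose that $\partial\mc N\neq\emptyset$. Since $H_*(\mc N,\partial\mc N;\mb Z_2)\neq0$, some map $(D^m,\partial D^m)\to(\mc N,\partial\mc N)$ cannot be deformed into $\partial\mc N$ with its boundary values fixed. Choose $A_2<A_1$ such that $\{|\Sigma_\eta|>A_2\}$ lies in a collar of $\partial\mc N$. Then every map in this relative homotopy class meets $\{|\Sigma_\eta|\leq A_2\}$. To remove the boundary, pull everything back to the double of $\mc N$ by a smooth folding map.

Take $\kappa\leq\min(c_1,c_2)$, and lift the disk by Lemma \ref{lem:exist}. On its boundary $\Phi=-2A_1+o(1)$. On every homotopic disk $\max\Phi\geq-2A_2-o(1)$. Lemma \ref{lem:mm} gives a critical point of index at most $m$ with $\Phi\geq-2A_2-o(1)$. By Lemma \ref{lem:spread}, $\Phi=-E$ near this point. In particular $|\Sigma_\eta|\leq A_2+o(1)$, so $\eta$ is not on the fold. Thus we have a critical point of $E$. If $\partial\mc N=\emptyset$, we obtain one in the same way by minimizing $\Phi$.

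By Proposition \ref{prop:glue}, the corresponding surface is minimal. It consists of two copies of $\Sigma_\eta$ joined by $N$ necks, and its area is less than $2|\Sigma_\eta|$.
\end{proof}

\section{Min-max in a core}\label{sec:core}

\subsection{Construction of a well}
Let $U$ be a core. Attach a half-infinite product cylinder to each component of $\partial U$. Let $W$ be the first width of the resulting space, that is, the supremum of the first Almgren--Pitts widths of its compact subdomains. We use three known results.

\begin{enumerate}
\item[(a)] We have $0<W=\sum m_j|\Gamma_j|$, where the $\Gamma_j$ are minimal surfaces in the interior of $U$ and the $m_j$ are positive integers, with $m_j$ even if $\Gamma_j$ is one-sided. This is Song's min-max theorem for manifolds with cylindrical ends \cite{Song}. For $\partial U=\emptyset$ it follows from \cite{Zhou,Sha}.
\item[(b)] The level set flow of a strictly mean convex region in a closed three-manifold is nested and does not fatten, and its boundaries minimize area from the outside. It either vanishes or converges to a union of stable surfaces \cite{Whi}.
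\item[(c)] Minimal surfaces with bounded area and index subconverge, as varifolds and in Hausdorff distance, to a minimal surface. The convergence is smooth with multiplicity one unless the limit is stable \cite{Sha}.
\end{enumerate}

Let $\Omega\subset U$ be bounded by a strictly mean convex surface $S$ and some components of $\partial U$. Fill in $\partial U$ by handlebodies, and apply (b) to the union of $\Omega$ with the adjacent ones. The flow cannot cross $\partial U$, and there is no stable surface in the interior of $U$. So it sweeps out all of $\Omega$. Continuing along the cylinders, we see that $\Omega$ and its cylinders are swept out by surfaces of area at most $|S|$, with no concentration of mass.

\begin{proposition}\label{prop:well}
Every core contains a well.
\end{proposition}

\begin{proof}
\noindent{\bf Step I: surfaces of area $W$.}
Let $\Gamma$ be a minimal surface in the interior of $U$. It is not stable. Let $\varphi>0$ be the first eigenfunction on its two-sided cover.

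Suppose that $\Gamma$ is two-sided. Then it separates $U$; otherwise an area minimizer in its integral homology class would have a stable interior component. Let $X_s$ be the flow of a vector field that extends $\varphi$ times the unit normal. Fix a small $s_0>0$. For all $\Sigma$ smoothly close to $\Gamma$, the function $s\mapsto|X_s\Sigma|$ is strictly concave on $[-s_0,s_0]$ with an interior maximum. Also, the regions beyond $X_{\pm s_0}\Sigma$ are strictly mean convex. Combining the three sweepouts gives
\begin{equation}\label{eq:ridge}
\max_{|s|\leq s_0}|X_s\Sigma|\geq W .
\end{equation}
In particular $|\Gamma|\geq W$.

Suppose that $\Gamma$ is one-sided. Multiply $\varphi$ by a logarithmic cutoff to get a function $\psi\geq0$ that vanishes on a small disk and is $H^1$-close to $\varphi$. Consider the regions $\{\dist(\cdot,\Gamma)<s\psi\}$ for $0\leq s\leq s_0$. Then interpolate linearly from $s_0\psi$ to $s_0\varphi$, and finally sweep out the mean convex complement. The second variation is negative in all of these directions, and the disk is missing during the first stage. So for small $s_0$, all areas are bounded by a number less than $2|\Gamma|$. Hence $W<2|\Gamma|$.

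By (a), the set $K$ of two-sided interior minimal surfaces of area $W$, each with a choice of normal, is nonempty. They have index one, since otherwise a small deformation along the second eigenfunction would violate \eqref{eq:ridge}. By the maximum principle, none of them lies in a contracting collar of $\partial U$. So by (c), $K$ is compact in the smooth topology.

\medskip
\noindent{\bf Step II: reduction to finite dimensions.}
By compactness, there is a finite-dimensional space $\mc V\subset C^\infty(U)$ such that, on each $\Gamma\in K$, the second variation is positive definite on $\mc V^\perp$. Locally $K$ lies in a finite-dimensional family of surfaces. So after a small generic perturbation of $\mc V$, restriction to each $\Gamma\in K$ is injective on $\mc V$.

For $\Sigma$ near $K$ in $C^{2,\alpha}$, let $\varphi_\Sigma$ be the normalized first eigenfunction of $L$ in Fermi coordinates. Put
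\[
\mc Z_\Sigma=\Big\{Z|_\Sigma:Z\in\mc V,\ \int_\Sigma Z\varphi_\Sigma=0\Big\}.
\]
Then $\mc Z_\Sigma^\perp=\mc V^\perp\oplus\mb R\varphi_\Sigma$. The form of $L$ is positive definite on the first summand and negative on the second, so it is nondegenerate on $\mc Z_\Sigma^\perp$. By the implicit function theorem, the surfaces near $K$ with $H\in\mc Z_\Sigma$ form a manifold $\mc N'$ of dimension $\dim\mc Z_\Sigma$. They are smooth, and $\mc N'$ contains $K$. Along $K$ its tangent space is $\{u:Lu\in\mc Z_\Sigma\}$, which meets $\mc Z_\Sigma^\perp$ trivially. So conditions (1) and (2) of Definition \ref{def:well} hold near $K$.

Let $\Sigma\in\mc N'$ be close to $K$, and let $X_s$ be generated by an extension of $\varphi_\Sigma$ times the normal. The proof of \eqref{eq:ridge} applies to this flow. The maximum is attained at $s=0$, because $\int H\varphi_\Sigma=0$. Hence $|\Sigma|\geq W$. If equality holds, then $\Sigma$ minimizes the left side of \eqref{eq:ridge} among nearby surfaces. The first variation of that functional at $\Sigma$ is the first variation of area, so $\Sigma\in K$.

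Thus on a neighborhood of $K$ in $\mc N'$, the area takes its minimum exactly on the compact set $K$. For a regular value $A_1>W$ close to $W$, a component of $\{|\Sigma|\leq A_1\}$ that meets $K$ is a well.
\end{proof}

\subsection{Main result}
\begin{theorem}\label{thm:main}
Every closed orientable Riemannian three-manifold contains a closed connected orientable embedded minimal surface of each sufficiently large genus. If it has no crest, these surfaces can be chosen with uniformly bounded area.
\end{theorem}

\begin{proof}
Suppose that $M$ contains a crest. If $\mk h=0$, Theorem B gives every genus $\mk g\geq2$ by taking $n=\mk g-\mk e$. If $\mk h\geq1$, apply Theorem B for the finitely many values $0\leq n<2\mk h$. The numbers $k\mk h+n+\mk e$, with $k$ even and large, include all large integers.

If there is no crest, then $M$ contains a core by Proposition \ref{prop:alternative}, and hence a well by Proposition \ref{prop:well}. The conclusion follows from Theorem \ref{thm:double}.
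\end{proof}

\end{document}
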